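\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\fp}{\mathrm{f.p.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Blow Up for Marangoni Flows with Arbitrary Nonuniform Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations of a reduced, inertia-free model by Thess, Spirn and J\"uttner \cite{TSJ1,TSJ2} indicate that thermocapillary flows without heat conduction generally become singular in finite time. We prove two theorems showing that there are no exceptions. The first concerns the full viscous Boussinesq system in a two or three dimensional layer with a Marangoni stress on its flat upper surface. Every regular solution whose initial surface tension is not constant has a finite lifespan. No symmetry, sign or size condition is imposed on the data. The second concerns a freely deforming planar drop in a Stokes fluid of the same viscosity. If the largest curvature of the initial drop is at most twice the smallest, then every nonconstant positive surface tension leads to blow up, although the drop stays convex with bounded curvature.
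\end{abstract}

\maketitle

\section{Introduction}

This paper is about the loss of regularity in flows driven by variations of surface tension. The standard setting, going back to Pearson \cite{Pearson}, is a horizontal layer with a rigid bottom and a flat upper surface. Let $\Omega=\T^n\times(0,1)$, where $n=1$ or $2$, and put $d=n+1$. We write points as $(x,z)$, with $z$ the depth, and vectors as $u=(u',u_d)$. The surface is $\Gamma=\{z=0\}$. When heat conduction is neglected, the velocity and the temperature satisfy
\begin{align}
u_t+u\cdot\nabla u-\Delta u+\nabla P&=\beta\theta e_d,\qquad \dv u=0, \label{NS}\\
\theta_t+u\cdot\nabla\theta&=0, \label{heat}
\end{align}
with the boundary conditions
\begin{equation}\label{BC}
u=0\ \text{ on }\{z=1\},\qquad u_d=0,\quad -\partial_zu'=\nabla_x\sigma\ \text{ on }\Gamma .
\end{equation}
Here $\beta\in\R$, and the surface tension $\sigma=\Sigma(\theta|_\Gamma)$ is a given smooth function of the temperature. The viscosity has been scaled to one. If $v=u'|_\Gamma$ is the surface velocity, then
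\begin{equation}\label{transport}
\sigma_t+v\cdot\nabla\sigma=0\quad\text{on }\T^n.
\end{equation}

Without the Marangoni stress, the two dimensional system \eqref{NS}, \eqref{heat} is globally regular; see Chae \cite{Chae}, Hou and Li \cite{HouLi}, and Lai, Pan and Zhao \cite{LPZ}. For the Marangoni problem with heat conduction, see Wagner \cite{Wagner}. The non-conducting case was considered by Thess, Spirn and J\"uttner \cite{TSJ1,TSJ2}. They neglected inertia and buoyancy, so that $v$ becomes a linear function of $\sigma$. For an infinitely deep fluid this gives
\begin{equation}\label{reduced}
\sigma_t+v\cdot\nabla\sigma=0,\qquad v=\tfrac12\nabla\Lambda^{-1}\sigma,\qquad \Lambda=(-\Delta_x)^{1/2}.
\end{equation}
Their computations indicated that smooth data generally produce a singularity in finite time.

The reduced equation \eqref{reduced} is by now well studied. For $n=1$ it is the equation of C\'ordoba, C\'ordoba and Fontelos, who proved blow up first for even data \cite{CCF1} and then for a much wider class \cite{CCF2}. For higher dimensions see Balodis and C\'ordoba \cite{BC}, and \cite{Zhang} for recent results on radial data. Silvestre and Vicol \cite{SV} gave four further proofs in one dimension. One of them, which they note was found independently by Chan and Vasseur, uses De Giorgi iteration to force the maximum of the solution to decrease. This is impossible for a regular solution of a transport equation. As far as we recall, Alonso-Or\'an and Mart\'{\i}nez later adapted that argument to several dimensions.

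All of these results start from an explicit law for $v$. They leave open whether the prediction of \cite{TSJ1,TSJ2} holds for the fluid equations themselves, where $v$ depends on the whole history of a nonlinear bulk flow, or for a surface that can bend.

\medskip
Our first result, Theorem \ref{layer}, answers the first question completely. A regular solution of \eqref{NS}--\eqref{BC}, in two or three dimensions, can be global only if its surface tension is constant. We use the De Giorgi mechanism of \cite{SV}, and there are three obstacles to overcome. The inertial contribution to $\dv v$ cannot be treated as an error term with the available bounds. It is, however, a time derivative, and we remove it by changing the measure on the surface. This device is modeled on the use of the effective viscous flux in compressible flow \cite{Hoff,Lions,VK}. Next, the three dimensional bulk flow is not known to obey subcritical bounds, and we obtain such bounds along a sequence of late time intervals. Finally, De Giorgi iteration needs the set where $\sigma$ is near its maximum to be small, which may fail. In that case we apply the iteration to the minimum, backwards in time.

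\medskip
Our second result, Theorem \ref{drop}, deals with a free boundary. We consider a planar drop in a Stokes fluid of the same viscosity, with the surface tension carried by the particles of the interface. For an explicit class of convex shapes, every nonconstant positive surface tension leads to blow up. The shape is controlled by the maximum principle for curvature that Tong and Wei \cite{TW} found for the Peskin problem. They used it to prove global regularity when the tension is proportional to the stretching. A transported tension does not weaken when the interface contracts, and the outcome is the opposite.

\medskip
Both proofs are by contradiction, and they do not describe the profile of the singularity. They show that neither inertia, buoyancy, nor the bending of a moderately deformed drop can prevent it, however small the initial variation of the tension may be.

\section{Derivation of the Surface Equations}\label{deriv}

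In each problem we need the rate at which the flow stretches the surface. We compute it in this section.

\subsection*{The layer}
We call a solution of \eqref{NS}--\eqref{BC} \emph{regular} on $[0,T)$ if, for some $p>5$ and all $T'<T$,
\[
u\in W^{1,p}(0,T';L^p)\cap L^p(0,T';W^{2,p}),\qquad \theta\in L^\infty(0,T';W^{2,p}).
\]
Then $\nabla u$ is continuous up to the boundary. Hence $\|\theta\|_{L^\infty}$, $\min\sigma$ and $\max\sigma$ do not depend on time.

Let $\Psi$ be a divergence free field with $\Psi=0$ at $z=1$ and $\Psi_d=0$ on $\Gamma$. Testing \eqref{NS} with $\Psi$ gives
\begin{equation}\label{weak}
\int_\Omega u_t\cdot\Psi+\int_\Omega\nabla u:\nabla\Psi
=\int_\Omega\big(u\otimes u:\nabla\Psi+\beta\theta\Psi_d\big)+\int_\Gamma\nabla\sigma\cdot\Psi'.
\end{equation}
The choice $\Psi=u$, together with \eqref{heat} and \eqref{transport}, yields
\[
\frac{d}{dt}\left(\frac12\int_\Omega|u|^2+\int_\Gamma\sigma-\beta\int_\Omega z\theta\right)=-\int_\Omega|\nabla u|^2 .
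\]
The last two terms in the parentheses are bounded. By the Poincar\'e inequality, every global regular solution therefore satisfies
\begin{equation}\label{energy}
\int_0^\infty\|u(t)\|_{H^1(\Omega)}^2\,dt<\infty .
\end{equation}

Now fix a smooth cutoff $\chi(z)$ equal to $1$ for $z\le1/4$ and to $0$ for $z\ge 1/2$. Define an operator $E$ from functions on $\Gamma$ to vector fields in $\Omega$ by $E1=0$ and
\begin{equation}\label{ext}
Ee^{i\xi\cdot x}=\frac{e^{i\xi\cdot x}}{2}\left(\frac{i\xi}{|\xi|}\,\partial_z\big(\chi ze^{-|\xi|z}\big),\ |\xi|\chi ze^{-|\xi|z}\right),\qquad \xi\in\Z^n\setminus\{0\}.
\end{equation}
For smooth $h$, the field $Eh$ is admissible in \eqref{weak}, and on $\Gamma$ we have
\[
(Eh)'=\tfrac12\nabla\Lambda^{-1}h,\qquad -\partial_z(Eh)'=\nabla h .
\]
A direct computation shows that $Bh:=-\Delta Eh+\nabla(\Lambda e^{-z\Lambda}h)$ vanishes for $z\le1/4$. Thus the symbol of $B$ decays exponentially in $|\xi|$, uniformly in $z$. Integrating by parts,
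\[
\int_\Omega\nabla u:\nabla Eh=\int_\Omega u\cdot Bh-\int_\Gamma h\dv v,\qquad
\int_\Gamma\nabla\sigma\cdot(Eh)'=\frac12\int_\Gamma h\Lambda\sigma .
\]
We substitute these into \eqref{weak} and use stars for adjoints. The result is the identity
\begin{equation}\label{flux}
\dv v=-\tfrac12\Lambda\sigma+b_t-R,
\end{equation}
where
\begin{equation}\label{bR}
b=E^*u,\qquad R=N+\beta E^*(\theta e_d)-B^*u,\qquad N=(\nabla E)^*(u\otimes u)=-E^*(u\cdot\nabla u).
\end{equation}
The first term in \eqref{flux} is the one retained in \eqref{reduced}. To remove the second, set $\rho=e^{-b}$. If $f=F(\sigma)$ with $F$ Lipschitz, then $f$ solves \eqref{transport}, and so
\begin{equation}\label{weighted}
\frac{d}{dt}\int_{\T^n}\rho f=\int_{\T^n}\rho f\,(\dv v-b_t-v\cdot\nabla b)
=-\int_{\T^n}\rho f\left(\tfrac12\Lambda\sigma+G\right),
\end{equation}
with $G=R+v\cdot\nabla b$.

\subsection*{The drop}
Identify $\R^2$ with $\mathbb C$. Let $X(a,t)$, $a\in\T$, be a counterclockwise parametrization of a simple closed curve $\Gamma_t$, with arc length $\ell$, unit tangent $\tau=e^{i\alpha}$ and curvature $\kappa=\alpha_\ell$. We scale the common viscosity of the two fluids to $1/4$. The problem is
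\begin{equation}\label{stokes}
\begin{gathered}
-\tfrac14\Delta u+\nabla P=\partial_\ell(\sigma\tau)\,\delta_{\Gamma_t},\qquad \dv u=0,\qquad u\to0\ \text{at infinity},\\
X_t=u(X,t),\qquad \sigma(X(a,t),t)=\sigma_0(a)>0 .
\end{gathered}
\end{equation}
By a \emph{regular} solution we mean a smooth family of embeddings $X(\cdot,t)$, with $\sigma_0$ smooth. Convolving with the Stokeslet and integrating by parts, as in \cite{TW}, we get
\begin{equation}\label{contour}
X_t=\frac1\pi\,\pv\int_{\Gamma_t}\sigma(Y)\re\left[\frac{\tau(Y)^2}{(Y-X)^2}\right](Y-X)\,d\ell(Y).
\end{equation}
For distinct $X,Y\in\Gamma_t$ put
\[
r=|X-Y|,\qquad \Phi=\arg\frac{\tau(X)\tau(Y)}{(X-Y)^2},\qquad k=\frac{2\,(Y-X)\cdot i\tau(X)}{r^2},
\]
where the dot is the Euclidean scalar product. The angle $\Phi$ is symmetric in $X,Y$ and vanishes on circles. The number $k$ is the curvature of the circle which is tangent to $\Gamma_t$ at $X$ and passes through $Y$.

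The following identities are due to Tong and Wei \cite{TW}. We include a derivation in our notation. Time derivatives are taken at fixed $a$.

\begin{lemma}\label{identities}
A regular solution of \eqref{stokes} satisfies
\begin{align}
\partial_t\log|X_a|&=\frac1\pi\,\pv\int_{\Gamma_t}\frac{\sigma(Y)\cos2\Phi-\sigma(X)\cos\Phi}{r^2}\,d\ell(Y),\label{stretch}\\
\kappa_t&=\frac3\pi\,\pv\int_{\Gamma_t}\sigma(Y)\cos2\Phi\,\frac{k-\kappa(X)}{r^2}\,d\ell(Y).\label{curv}
\end{align}
\end{lemma}

\begin{proof}
Near the diagonal, each kernel below is a smooth function of the two labels divided by an integer power of their difference. We may therefore differentiate under the integral sign if the integrals are read as Hadamard finite parts. For a simple pole the finite part is the principal value.

To compute the kernels, choose coordinates in which $Y=0$ and $\tau(Y)=1$, and write $X=re^{i\phi}$. Then $\Phi=\alpha-2\phi$, and the kernel of \eqref{contour} is $V=-\frac12(X^{-1}+X\bar X^{-2})$. We have
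\[
\bar\tau\,\partial_\ell V=V_X+\bar\tau^2V_{\bar X}=\frac{e^{-2i\Phi}-i\sin2\phi}{r^2}.
\]
Since $\bar\tau\,\partial_\ell X_t=\partial_t\log|X_a|+i\alpha_t$, the kernels for $\partial_t\log|X_a|$ and $\alpha_t$ are $r^{-2}\cos2\Phi$ and $-r^{-2}(\sin2\Phi+\sin2\phi)$. Also,
\[
\fp\int\frac{\cos\Phi}{r^2}\,d\ell(Y)=\re\left[\tau(X)\,\fp\oint\frac{dY}{(Y-X)^2}\right]=0,
\]
and \eqref{stretch} follows.

Let $\psi=\alpha-\phi=\Phi+\phi$. Then $k=2r^{-1}\sin\psi$, $r_\ell=\cos\psi$, $\phi_\ell=k/2$ and $\Phi_\ell=\kappa-k$. Using $\cos\psi\,(\sin2\Phi+\sin2\phi)=\sin\psi\,(\cos2\Phi+\cos2\phi)$, we find
\[
-\partial_\ell\frac{\sin2\Phi+\sin2\phi}{r^2}=\frac{(3k-2\kappa)\cos2\Phi}{r^2}.
\]
As $\kappa_t=\partial_\ell(\alpha_t)-\kappa\,\partial_t\log|X_a|$, this gives \eqref{curv}.
\end{proof}

Local existence for both problems follows standard lines. We only indicate how, since the theorems below apply to any regular solution and their proofs do not use it. For the layer, one takes smooth data compatible with \eqref{BC} and iterates between the transport estimate in $W^{2,p}$ and maximal $L^p$ regularity for the Stokes system \cite{PS}. The stress $\nabla_x\sigma$ is an admissible boundary datum because $\theta_t\in L^\infty W^{1,p}$. For the drop, the principal part of the right hand side of \eqref{curv} is $-\sigma|\partial_\ell|\kappa$. With $\alpha$ as the coordinate on a convex curve, one has a first order parabolic equation for $\kappa$ coupled to a transport equation for $\sigma$. The transport velocity is of order zero in $(\kappa,\sigma)$, and the energy method applies. For graphs with constant tension see \cite{MP}.

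\section{The Boussinesq System in a Layer}\label{layersec}

Our main result is as follows.

\begin{theorem}\label{layer}
Let $d=2$ or $3$, let $\beta\in\R$, and let $(u,\theta)$ be a regular solution of \eqref{NS}--\eqref{BC} on $[0,T)$. If $\sigma(\cdot,0)$ is not constant, then $T<\infty$.
\end{theorem}

We will show that, for a global solution, $\sigma$ is close to a constant in $L^2$ on suitable late time intervals. The next lemma upgrades this to a pointwise statement, which conflicts with the conservation of $\min\sigma$ and $\max\sigma$. It is a weighted, forced and two sided version of the argument in \cite{SV}, and is proved in the appendix. The $H^{1/2}$ norm is the inhomogeneous one.

\begin{lemma}\label{DG}
Let $n\in\{1,2\}$, and let $\sigma:\T^n\times[0,1]\to[m,M]$ be continuous. Let $\rho$ and $g\ge0$ satisfy $K^{-1}\le\rho\le K$ and $\|g\|_{L^4(\T^n\times[0,1])}\le K$. Suppose that for every $\lambda\in[m,M]$ and both choices of sign, with $f=\max(\pm(\sigma-\lambda),0)$, the function $t\mapsto\int\rho f$ is absolutely continuous and
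\begin{equation}\label{DGineq}
\pm\frac{d}{dt}\int_{\T^n}\rho f+\frac1K\|f\|_{H^{1/2}}^2\le\int_{\T^n}gf .
\end{equation}
Then for every $\delta>0$ there is $\epsilon=\epsilon(\delta,K)>0$ with the following property. If $\sigma_*\in[m,M]$ and $\|\sigma-\sigma_*\|_{L^2(\T^n\times[0,1])}\le\epsilon$, then
\[
\max\sigma(\cdot,1)\le\sigma_*+\delta,\qquad \min\sigma(\cdot,0)\ge\sigma_*-\delta .
\]
\end{lemma}

Most of this section is spent on verifying these hypotheses. Let $m$ and $M$ be the minimum and maximum of $\sigma(\cdot,0)$.

\begin{lemma}\label{key}
Let $(u,\theta)$ be a global regular solution. There are intervals $I_j=[t_j,t_j+1]$, with $t_j\to\infty$, on which the following hold with constants independent of $j$.

\smallskip
{\bf (a)} For every $q<\infty$, $\sup_{t\in I_j}\|u(t)\|_{L^q(\Omega)}\le C_q$.

\smallskip
{\bf (b)} $\sup_{t\in I_j}\|b(t)\|_{C^{3/4}(\T^n)}\le C$ and $\|G\|_{L^4(\T^n\times I_j)}\le C$.

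\smallskip
{\bf (c)} Inequality \eqref{DGineq} holds on $I_j$ with $\rho=e^{-b}$ and $g=C(1+|G|)$.

\smallskip
{\bf (d)} There is $\sigma_*\in[m,M]$ such that $\|\sigma-\sigma_*\|_{L^2(\T^n\times I_j)}\to0$.
\end{lemma}

For part (a) we need the classical $L^r$ theory of the Stokes operator. Let $\A$ be the Stokes operator in $\Omega$ with the conditions \eqref{BC} for $\sigma=0$. Reflection across $\Gamma$, even for $u'$ and odd for $u_d$, identifies $\A$ with a restriction of the no-slip Stokes operator in $\T^n\times(-1,1)$. For $1<r<\infty$ the Helmholtz projection is bounded on $L^r$, and $-\A$ generates an analytic semigroup on solenoidal $L^r$ fields, with domain contained in $W^{2,r}$. See \cite{Giga,PS} for bounded domains and \cite{AS} for the infinite layer; the localization proof in \cite{PS} applies equally to the periodic layer. By interpolation,
\begin{equation}\label{semigroup}
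\|e^{-t\A}\varphi\|_{H^{\gamma,r}}\le Ct^{-\gamma/2}\|\varphi\|_{L^r},\qquad 0\le\gamma\le2,\quad 0<t\le2 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{key}(a)]
Let $s<t\le s+2$ and $6\le q<\infty$. Take a smooth solenoidal $\varphi$ with compact support in $\Omega$ and $\|\varphi\|_{L^{q'}}\le1$. Using $\Psi(t')=e^{-(t-t')\A}\varphi$ in \eqref{weak}, we obtain
\[
\int_\Omega u(t)\cdot\varphi=\int_\Omega u(s)\cdot\Psi(s)+\int_s^t\left[\int_\Omega\big(u\otimes u:\nabla\Psi+\beta\theta\Psi_d\big)-\int_\Gamma\sigma\dv_x\Psi'\right]dt'.
\]
Choose $\gamma\in(1+1/q',2)$. By the trace theorem and \eqref{semigroup}, the boundary integral is at most $C\|\sigma\|_{L^\infty}(t-t')^{-\gamma/2}$, which is integrable in $t'$. The buoyancy term is bounded. For the nonlinear term, let $r\in\{5,6\}$ and suppose that
\[
\mu:=\frac12+\frac32\left(\frac2r-\frac1q\right)<1 .
\]
Since $d\le3$, we have $H^{2\mu-1,q'}\subset L^{(r/2)'}$, and hence $\|\nabla\Psi(t')\|_{L^{(r/2)'}}\le C(t-t')^{-\mu}$. By duality,
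\begin{equation}\label{duhamel}
\|u(t)\|_{L^q}\le C(t-s)^{-\frac32(\frac16-\frac1q)}\|u(s)\|_{L^6}+C+C\int_s^t(t-t')^{-\mu}\|u(t')\|_{L^r}^2\,dt'.
\end{equation}

By \eqref{energy}, there are $s_j\to\infty$ with $\|u(s_j)\|_{L^6}\le1$, and $\epsilon_j:=\|u\|_{L^2(\Omega\times[s_j,s_j+2])}\to0$. First take $q=6$ and $r=5$, so that $\mu=17/20$. We use $\|u\|_{L^5}^2\le\|u\|_{L^2}^{1/5}\|u\|_{L^6}^{9/5}$ and H\"older's inequality in time with exponents $10/9$ and $10$. The continuous function $U(t)=\sup_{[s_j,t]}\|u\|_{L^6}$ then satisfies
\[
U(t)\le C_0+C\epsilon_j^{1/5}U(t)^{9/5},\qquad s_j\le t\le s_j+2,
\]
where we may assume $C_0\ge1$. For large $j$, continuity gives $U\le2C_0$ on this interval.

Next take $r=6$ and any finite $q\ge 6$, so that $\mu=1-\frac{3}{2q}$. Then \eqref{duhamel} with $s=s_j$ bounds $\|u\|_{L^q}$ on $[s_j+1,s_j+2]$. We set $t_j=s_j+1$ and discard finitely many $j$.
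\end{proof}

\begin{proof}[Proof of Lemma \ref{key}(b)]
Let $P_l$, $l\ge0$, be smooth projections to horizontal frequencies $|\xi|\sim2^l$. At these frequencies and at depth $z$, the multiplier \eqref{ext} obeys the estimates of a symbol of order zero, with an extra factor $e^{-c2^lz}$. By the inequalities of Bernstein and H\"older, for $1\le r\le s\le\infty$,
\begin{equation}\label{LP}
\|P_lE^*F\|_{L^s(\T^n)}\le C2^{ln(\frac1r-\frac1s)}\int_0^1e^{-c2^lz}\|F(\cdot,z)\|_{L^r}\,dz
\le C2^{-l(1-\frac dr+\frac ns)}\|F\|_{L^r(\Omega)} .
\end{equation}
The same bound holds for $(\nabla E)^*$ with an additional factor $2^l$.

In the rest of this proof, unlabeled norms are over $\T^n\times I_j$. We use part (a) with $q=60$. From \eqref{LP} with $(r,s)=(60,\infty)$ we get $\|P_lb\|_{L^\infty}\le C2^{-19l/20}$. Since $b$ has mean zero, the H\"older bound follows.

Next, $\nabla b=E^*\nabla_xu$, so \eqref{LP} with $r=s=2$ and \eqref{energy} give $\|P_l\nabla b\|_{L^2}\le C2^{-l/2}$. We also have $\|P_l\nabla b\|_{L^\infty}\le C2^{l/20}$. Interpolating,
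\[
\|P_l\nabla b\|_{L^8}\le C2^{-l/8+3l/80},
\]
which is summable in $l$. As $u$ vanishes at $z=1$,
\[
\int_\Gamma|v|^8\le8\int_\Omega|u|^7|\nabla u|\le8\|u\|_{L^{14}(\Omega)}^7\|\nabla u\|_{L^2(\Omega)} .
\]
Thus $\|v\|_{L^8}\le C$, and consequently $\|v\cdot\nabla b\|_{L^4}\le C$.

For $N$ we use both expressions in \eqref{bR}. The first, with $(r,s)=(30,\infty)$, gives $\|P_lN\|_{L^\infty}\le C2^{l/10}$. The second, with $r=s=3/2$ and $\|u\cdot\nabla u\|_{L^{3/2}(\Omega)}\le\|u\|_{L^6(\Omega)}\|\nabla u\|_{L^2(\Omega)}$, gives $\|P_lN\|_{L^{3/2}}\le C2^{-l/3}$. Therefore
\[
\|P_lN\|_{L^4}\le\|P_lN\|_{L^{3/2}}^{3/8}\|P_lN\|_{L^\infty}^{5/8}\le C2^{-l/16}.
\]
Finally, $E^*(\theta e_d)$ is bounded by \eqref{LP} with $r=s=\infty$, and $|B^*u|\le C\|u\|_{L^2(\Omega)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}(c)]
Let $f=(\sigma-\lambda)_+$ and $\tilde f=(\lambda-\sigma)_+$. The kernel $J(x-y)$ of $\Lambda$ is positive and comparable to $|x-y|^{-n-1}$, where $|x-y|$ is the distance on the torus. By symmetrization,
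\[
\int\rho f\Lambda\sigma=\frac12\iint J(x-y)\big(\rho(x)f(x)-\rho(y)f(y)\big)\big(\sigma(x)-\sigma(y)\big)\,dx\,dy .
\]
Write $\sigma=\lambda+f-\tilde f$. Since $f\tilde f=0$, the contribution of $-\tilde f$ to the product in the integrand is
\[
\rho(x)f(x)\tilde f(y)+\rho(y)f(y)\tilde f(x)\ge0 .
\]
By Young's inequality, the contribution of $f$ is at least
\[
\frac{\rho(x)}2\big(f(x)-f(y)\big)^2-\frac{f(y)^2}{2\rho(x)}\big(\rho(x)-\rho(y)\big)^2 .
\]
By part (b), $\rho$ is bounded above and below, and $(\rho(x)-\rho(y))^2\le C|x-y|^{3/2}$, which is integrable against $J$. As $0\le f\le M-m$, we conclude that
\[
\int\rho f\Lambda\sigma\ge c\|f\|_{H^{1/2}}^2-C\int f .
\]
Inserting this into \eqref{weighted} proves \eqref{DGineq} with the plus sign. The same estimate for $-\sigma$ reads $-\int\rho\tilde f\Lambda\sigma\ge c\|\tilde f\|_{H^{1/2}}^2-C\int\tilde f$, and gives the minus sign.
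\end{proof}

\begin{proof}[Proof of Lemma \ref{key}(d)]
Part (c) with $\lambda=m$ gives
\begin{equation}\label{half}
\int_{I_j}\|\sigma\|_{H^{1/2}}^2\,dt\le C .
\end{equation}
Let $c_\xi(t)=\int\sigma e^{i\xi\cdot x}\,dx$. By \eqref{transport} and the trace theorem,
\[
|c_\xi'(t)|\le C_\xi\|\sigma\|_{H^{1/2}}\|v\|_{H^{1/2}}\le C_\xi\|\sigma\|_{H^{1/2}}\|u\|_{H^1(\Omega)} .
\]
In view of \eqref{energy} and \eqref{half}, the oscillation of each $c_\xi$ on $I_j$ tends to zero.

Let $\xi\ne0$, and take $\omega\in C_c^\infty([0,1))$ with $\omega(0)=0$ and $\omega'(0)=1$. In \eqref{weak} use
\[
\Psi=e^{i\xi\cdot x}\left(i\xi|\xi|^{-2}\omega'(z),\ \omega(z)\right),
\]
for which the boundary term equals $c_\xi(t)$. Multiply by $\zeta(t-t_j)$, where $\zeta\in C_c^\infty(0,1)$ is nonnegative with integral one, and integrate by parts in time. All terms containing $u$ tend to zero by \eqref{energy}. Hence
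\[
\limsup_{j\to\infty}\left|\int\zeta(t-t_j)c_\xi(t)\,dt\right|\le C|\beta|\,\|\theta\|_{L^\infty}\|\omega\|_{L^1}.
\]
The norm $\|\omega\|_{L^1}$ can be made arbitrarily small, so $\sup_{I_j}|c_\xi|\to0$.

After passing to a subsequence, the mean of $\sigma$ converges uniformly on $I_j$ to some $\sigma_*\in[m,M]$. By \eqref{half}, the frequencies $|\xi|>Q$ contribute at most $C/Q$ to $\|\sigma-\sigma_*\|_{L^2(\T^n\times I_j)}^2$. This proves (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{layer}]
Suppose that $T=\infty$, and let $\delta=(M-m)/3>0$. By Lemma \ref{key}, the hypotheses of Lemma \ref{DG} hold on all the intervals $I_j$ with the same $K$, and the smallness condition holds for large $j$. For such $j$,
\[
M-m=\max\sigma(\cdot,t_j+1)-\min\sigma(\cdot,t_j)\le2\delta,
\]
which is a contradiction.
\end{proof}

\begin{remark}
In two dimensions the hypothesis is also necessary. If $\sigma(\cdot,0)$ is constant, the Marangoni stress vanishes for all time. Then $u$ solves the planar Navier--Stokes equations with a bounded force, and the solution is global, as in \cite{Chae,HouLi,LPZ}.
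\end{remark}

\begin{remark}
The blow up does not require a large velocity. The spectrum of $\A$ is positive, so \eqref{semigroup} holds for all $t>0$ with an additional factor $e^{-ct}$. The proof of \eqref{duhamel} with $q=r=6$ then gives
\[
\sup_{[0,t]}\|u\|_{L^6}\le C\big(\|u_0\|_{L^6}+M-m+|\beta|\,\|\theta_0\|_{L^\infty}\big)+C\sup_{[0,t]}\|u\|_{L^6}^2 .
\]
For small data, $u$ therefore stays small in the subcritical space $L^6$ up to the blow up time.
\end{remark}

\section{Blow Up for a Deformable Drop}\label{dropsec}

We now turn to the free boundary problem \eqref{stokes}. Let $\kappa_+(t)$ and $\kappa_-(t)$ be the largest and smallest curvature of $\Gamma_t$.

\begin{theorem}\label{drop}
Let $X$ be a regular solution of \eqref{stokes} on $[0,T)$ with $0<\kappa_+(0)\le2\kappa_-(0)$. Then
\begin{equation}\label{pinch}
\kappa_-(0)\le\kappa\le\kappa_+(0)\qquad\text{for all }t\in[0,T).
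\end{equation}
If $\sigma_0$ is not constant, then $T<\infty$.
\end{theorem}

There is no restriction on the ratio $\max\sigma_0/\min\sigma_0$. On a curve of positive curvature we use the tangent angle $\alpha\in\T$ as a coordinate, so that $d\ell=\rho\,d\alpha$ with $\rho=1/\kappa$. This $\rho$ will be the weight in Lemma \ref{DG}. Put
\[
\rho_-=\frac1{\kappa_+},\qquad \rho_+=\frac1{\kappa_-},\qquad D=\int_\T(\rho-\rho_-)\,d\alpha .
\]
The quantity $D$ vanishes only for circles. We begin with some geometric estimates.

\begin{lemma}\label{geom}
Consider a simple closed curve with $0<\kappa_+\le2.2\,\kappa_-$. For any two distinct points on it,
\[
\kappa_-\le k\le\kappa_+,\qquad |\Phi|\le2\arcsin\frac38<\frac\pi4,\qquad |\Phi|\le C\kappa_+\min(r,D).
\]
Moreover, $\kappa_+r$ is comparable to the distance in $\T$ between the two tangent angles. All constants are absolute.
\end{lemma}

\begin{proof}
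By Blaschke's rolling theorem \cite{Blaschke}, the disc of radius $\rho_-$ tangent from inside at any point lies in the drop, and the corresponding disc of radius $\rho_+$ contains the drop. This is the bound on $k$.

On one of the two arcs joining the points, the tangent turns by an angle $2A\le\pi$. After a rotation, the chord is
\[
Z=\int_{-A}^A\rho(\alpha)e^{i\alpha}\,d\alpha,\qquad\text{and}\qquad \Phi=-2\arg Z .
\]
We have $2\rho_-\sin A\le\re Z\le r\le2A\rho_+$, which proves the last claim. Since $|\arg Z|\le A$, it also gives $|\Phi|\le C\kappa_+r$. Furthermore,
\[
|\im Z|=\left|\int_{-A}^A(\rho-\rho_-)\sin\alpha\,d\alpha\right|\le D\sin A,
\]
so $|\Phi|\le2|\im Z|/\re Z\le\kappa_+D$.

It remains to show that $|\arg Z|\le\gamma:=\arcsin(3/8)$. This is clear if $A\le\gamma$. Otherwise
\[
\im(e^{-i\gamma}Z)\le\rho_+\big(1-\cos(A-\gamma)\big)-\rho_-\big(1-\cos(A+\gamma)\big).
\]
The ratio $(1-\cos(A+\gamma))/(1-\cos(A-\gamma))$ decreases for $A\in(\gamma,\pi/2]$. At $A=\pi/2$ it equals $(1+\sin\gamma)/(1-\sin\gamma)=2.2$. So the right hand side is nonpositive, and $\arg Z\le\gamma$. The lower bound is symmetric.
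\end{proof}

From now on, constants may depend on $\kappa_\pm(0)$, $\min\sigma_0$ and $\max\sigma_0$, but not on time.

\begin{lemma}\label{round}
Under the curvature assumption of Theorem \ref{drop}, the bounds \eqref{pinch} hold and $\int_0^TD(t)\,dt\le C$.
\end{lemma}

\begin{proof}
The functions $\kappa_\pm$ are locally Lipschitz. At almost every time their derivatives equal $\kappa_t$ at a point where the extremum is attained. As long as $\kappa_+\le2.2\,\kappa_-$, Lemma \ref{geom} gives $\cos2\Phi\ge c>0$ and $\kappa_-\le k\le\kappa_+$. Then \eqref{curv} shows that $\kappa_+$ is nonincreasing and $\kappa_-$ is nondecreasing. By continuity the ratio $\kappa_+/\kappa_-$ never exceeds $2$, and \eqref{pinch} follows.

Let $X$ be a point of maximal curvature, and let $O=X+i\rho_-\tau(X)$ be the center of the osculating circle there. By the definition of $k$,
\[
|Y-O|^2-\rho_-^2=\rho_-r^2(\kappa_+-k)\ge0 .
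\]
Since $r\le C$, it follows that
\[
\frac{\kappa_+-k}{r^2}\ge c\big(|Y-O|-\rho_-\big)\ge c\big(H-\rho_-\big),
\]
where $H=-(Y-O)\cdot i\tau(Y)$ is the support function of the drop relative to $O$. By Cauchy's formula, $\int_\T H\,d\alpha$ equals the perimeter $\int_\T\rho\,d\alpha$. Hence \eqref{curv} yields $\kappa_+'\le-cD$. We integrate in time and use $\kappa_+>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drop}]
Only the last assertion remains. Suppose that $T=\infty$. We split \eqref{stretch} as
\[
\partial_t\log|X_a|=-\frac1\pi\,\pv\int_{\Gamma_t}\big(\sigma(X)-\sigma(Y)\big)\frac{\cos\Phi}{r^2}\,d\ell(Y)+W(X),
\]
where
\[
W(X)=\frac1\pi\int_{\Gamma_t}\sigma(Y)\frac{\cos2\Phi-\cos\Phi}{r^2}\,d\ell(Y).
\]
By Lemma \ref{geom},
\[
|W|\le C\int_{\Gamma_t}\frac{\min(r,D)^2}{r^2}\,d\ell\le CD .
\]
Let $f=F(\sigma)$ with $F$ Lipschitz. At fixed $a$, this function does not depend on time. The kernel $r^{-2}\cos\Phi$ is symmetric, so
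\begin{equation}\label{dropid}
\frac{d}{dt}\int_{\Gamma_t}f\,d\ell=-\frac1{2\pi}\iint\big(f(X)-f(Y)\big)\big(\sigma(X)-\sigma(Y)\big)\frac{\cos\Phi}{r^2}\,d\ell\,d\ell+\int_{\Gamma_t}fW\,d\ell .
\end{equation}
By Lemmas \ref{geom} and \ref{round}, the measure $r^{-2}\cos\Phi\,d\ell\,d\ell$ is comparable to $|\alpha-\alpha'|^{-2}\,d\alpha\,d\alpha'$, uniformly in time. For $f=\max(\pm(\sigma-\lambda),0)$ we have
\[
\pm\big(f(X)-f(Y)\big)\big(\sigma(X)-\sigma(Y)\big)\ge\big(f(X)-f(Y)\big)^2 .
\]
Thus $\sigma$, viewed as a function of $(\alpha,t)$, satisfies \eqref{DGineq} on every interval $[j,j+1]$, with $n=1$, $\rho=1/\kappa$, a constant $g$, and $K$ independent of $j$.

Next we check the smallness condition. Let $\bar\sigma(t)$ be the mean of $\sigma$ with respect to arc length. Taking $f=1$ and $f=\sigma$ in \eqref{dropid} gives
\[
\left|\frac{d}{dt}\int_{\Gamma_t}d\ell\right|\le CD,\qquad
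\frac{d}{dt}\int_{\Gamma_t}\sigma\,d\ell\le-c\|\sigma-\bar\sigma\|_{L^2(\T)}^2+CD .
\]
Since $D$ is integrable in time, the length converges, and its limit is positive by \eqref{pinch}. The positive quantity $\int\sigma\,d\ell$ converges as well, and $\int_0^\infty\|\sigma-\bar\sigma\|_{L^2}^2\,dt<\infty$. Hence $\bar\sigma(t)$ tends to a limit $\sigma_*$, and
\[
\|\sigma-\sigma_*\|_{L^2(\T\times[j,j+1])}\to0 .
\]
By Lemma \ref{DG}, for every $\delta>0$ and all large $j$,
\[
\max\sigma_0-\min\sigma_0=\max\sigma(\cdot,j+1)-\min\sigma(\cdot,j)\le2\delta .
\]
Therefore $\sigma_0$ is constant.
\end{proof}

\section{Appendix: The De Giorgi Iteration}

\begin{proof}[Proof of Lemma \ref{DG}]
The hypotheses are preserved when $\sigma(x,t)$ is replaced by $-\sigma(x,1-t)$ and time is reversed in $\rho$ and $g$. So it suffices to prove the upper bound, and we may assume $\sigma_*+\delta\le M$.

We will use the inequality
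\begin{equation}\label{GN}
\int_{\T^n}|f|^{2+1/n}\le C\|f\|_{L^1}^{1/n}\|f\|_{H^{1/2}}^2 .
\end{equation}
For $n=2$ it follows from $H^{1/2}\subset L^4$ and H\"older's inequality. For $n=1$ it follows from $\|f\|_{L^3}^3\le C\|f\|_{H^{1/6}}^3\le C\|f\|_{L^2}^2\|f\|_{H^{1/2}}$ and Nash's inequality $\|f\|_{L^2}^2\le C\|f\|_{L^1}\|f\|_{H^{1/2}}$.

For $l\ge0$ define
\[
f_l=\big(\sigma-\sigma_*-\delta(1-2^{-l})\big)_+,\qquad s_l=\tfrac12(1-2^{-l}),\qquad Q_l=\int_{s_l}^1\int_{\T^n}(1+g)f_l .
\]
Below, constants depend only on $K$ and $\delta$. There is a time in $[s_l,s_{l+1}]$ at which $\int f_l\le2^{l+2}Q_l$. Integrating \eqref{DGineq} from that time gives
\[
\sup_{[s_{l+1},1]}\|f_l\|_{L^1}+\int_{s_{l+1}}^1\|f_l\|_{H^{1/2}}^2\,dt\le C2^lQ_l .
\]
By \eqref{GN},
\[
\int_{s_{l+1}}^1\int_{\T^n}f_l^{2+1/n}\le C\big(2^lQ_l\big)^{1+1/n}.
\]
Where $f_{l+1}>0$ we have $f_l\ge\delta2^{-l-1}$. Hence $f_{l+1}^{4/3}\le C^{l+1}f_l^{2+1/n}$, and H\"older's inequality yields
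\[
Q_{l+1}\le\|1+g\|_{L^4}\left(\int_{s_{l+1}}^1\int_{\T^n}f_{l+1}^{4/3}\right)^{3/4}\le C^{l+1}Q_l^{\frac34(1+\frac1n)} .
\]
The last exponent is at least $9/8$, so $Q_l\to0$ if $Q_0$ is small enough. Since $Q_0\le C\epsilon$, this holds for a suitable $\epsilon(\delta,K)$. By continuity, $\sigma\le\sigma_*+\delta$ on $\T^n\times[1/2,1]$.
\end{proof}

\end{document}
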